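\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dC}{d_{\mathcal{C}}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\bdy}{\partial}
\newcommand{\Area}{\ensuremath{\mathbf{Area}}}
\newcommand{\Hom}{\ensuremath{\mathbf{Hom}}}
\newcommand{\Loop}{\ensuremath{\mathbf{Loop}}}
\newcommand{\Vol}{\ensuremath{\mathbf{Vol}}}
\newcommand{\Univ}{\ensuremath{\mathbf{Univ}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}

\begin{document}

\title{Heegaard distance and homomorphisms to three-manifold groups}
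\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
K~Hartshorn showed that a three-manifold with a Heegaard splitting of
high distance contains no embedded incompressible surface of small
genus.

We show that high distance controls all maps from small complexes into
the manifold. There is a constant $C$, independent of the genus, such
that if $M$ has a splitting of distance at least $Cn$ then every
homomorphism to $\pi_1(M)$ from a group presented with at most $n$
syllables factors through a free group. The linear rate is optimal. It
follows that $M$ satisfies the simple loop conjecture up to genus $n$,
and that $\pi_1(M)$ satisfies the same universal sentences of length
$n$ as a non-abelian free group. The main observation is that
normalizing a Heegaard surface of small area moves it only a
universally bounded distance in the curve complex.
\end{abstract}

\maketitle

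\section{Introduction}

The {\em distance} of a Heegaard splitting, defined by
J~Hempel~\cite{Hempel}, records how far apart the disks of the two
handlebodies lie in the curve complex. Splittings of high distance are
plentiful. A~Abrams and S~Schleimer~\cite{AS} proved that, when the
gluing map is altered by powers of a pseudo-Anosov map, the distance
either stays bounded or grows linearly, and they determined when each
case occurs. J~Maher~\cite{Maher} proved linear growth for random
gluing maps.

One wants to know what distance says about the manifold $M$. For
embedded surfaces there are good answers, which do not involve the
genus of the splitting. K~Hartshorn~\cite{Hartshorn} showed that an
incompressible surface of genus $n$ forces the distance to be at most
$2n$. M~Scharlemann and M~Tomova~\cite{ST} proved the analogue for a
second Heegaard surface.

The fundamental group is harder to reach, since its relations are
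carried by singular complexes. The usual route is through hyperbolic
geometry, as in the work of H~Namazi and J~Souto~\cite{NS,Souto}.
Estimates obtained in this way depend on the genus; T~Aougab, P~Patel
and S~Taylor~\cite{APT} give a version where the dependence is
polynomial.

Here we prove that, at every scale below the distance, all relations in
$\pi_1(M)$ come from a free group. A {\em syllable} is a power of a
generator. The {\em length} of a finite presentation is the total
number of syllables in its relators, and the length of a sentence is
the total number of syllables in its equations. Thus exponents cost
nothing.

\begin{theorem}
\label{Thm:Main}
There is a constant $C$ with the following property. Suppose that
$n \geq 1$ and that the closed orientable three-manifold $M$ has a
Heegaard splitting $V \cup_S W$, of any genus $g \geq 2$, with distance
at least $Cn$. Give $M$ its hyperbolic metric. Then the following
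hold:

\begin{list}{}{\setlength{\leftmargin}{4em}\setlength{\labelwidth}{3.5em}\setlength{\rightmargin}{2em}}
\item[\Area:] Every piecewise smooth map from a finite two-complex to
  $M$, of area at most $n$, is homotopic into $V$.

\item[\Hom:] If a group $\Gamma$ has a presentation of length at most
  $n$ then every homomorphism $\Gamma \to \pi_1(M)$ lifts to the free
  group $\pi_1(V)$.

\item[\Loop:] Every map to $M$ from a closed orientable surface of
  genus at most $n$ extends over a handlebody.

\item[\Vol:] If $N$ is an orientable hyperbolic three-manifold of
  volume at most $n$ then every homomorphism $\pi_1(N) \to \pi_1(M)$
  lifts to $\pi_1(V)$.

\item[\Univ:] A universal sentence of length at most $n$ holds in
  $\pi_1(M)$ if and only if it holds in the free group of rank two.
\end{list}
\end{theorem}

Area is counted with multiplicity. Nothing is assumed about the
injectivity radius of $M$, or about the kernels and images of the
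homomorphisms. In particular they may be surjective. The theorem of
Abrams and Schleimer shows that $Cn$ cannot be replaced by a sublinear
function; see Remark~\ref{Rem:Sharp}.

The simple loop conjecture predicts that a map from a closed orientable
surface to $M$, if not injective on fundamental groups, kills an
essential simple loop. J~Hass~\cite{Hass} proved this for Seifert
fibered spaces, and H~Rubinstein and S~Wang~\cite{RW} for graph
manifolds. Conclusion \Loop\ gives it, in genus at most $n$, for every
manifold of distance at least $Cn$. Conclusion \Univ\ has the following
companion.

\begin{corollary}
\label{Cor:Limit}
Suppose that the manifolds $M_i$ have Heegaard splittings whose
distances tend to infinity. Then every limit of marked subgroups of the
groups $\pi_1(M_i)$ is a limit group.

Furthermore, fix $g \geq 2$ and a universal sentence. Glue two
handlebodies of genus $g$ by a simple random walk on the mapping class
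group. The probability that the sentence holds in the resulting
fundamental group tends to one if it holds in non-abelian free groups,
and tends to zero otherwise.
\end{corollary}

O~Kharlampovich and R~Sklinos~\cite{KS} proved a lifting theorem and a
zero-one law of this kind for random groups of low density, using small
cancellation. Their law also covers $\forall\exists$ sentences. We do
not prove that for three-manifolds, and we prove nothing about the
simple loop conjecture when the genus is large compared to the
distance. We have not computed $C$.

Section~\ref{Sec:Hartshorn} fixes terminology and explains why the
argument for embedded surfaces does not suffice.
Sections~\ref{Sec:Graphs} and~\ref{Sec:Count} contain the combinatorial
part of the proof. The geometric part occupies
Sections~\ref{Sec:SmallArea} and~\ref{Sec:General}. It rests on the
min-max theory of D~Ketover, Y~Liokumovich and A~Song~\cite{KLS} and on
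the mean curvature flow with surgery of S~Brendle and
G~Huisken~\cite{BH}. In Section~\ref{Sec:Area} the two parts are
combined to prove \Area. The remaining conclusions are deduced in the
last two sections.

\section{Hartshorn's argument}
\label{Sec:Hartshorn}

\subsection{Terminology}
Throughout, $M = V \cup_S W$ is a Heegaard splitting of genus
$g \geq 2$. A {\em curve} is an essential simple closed curve in $S$,
or its isotopy class. We write $\iota$ for geometric intersection
number and $\dC$ for distance in the graph whose vertices are curves
and whose edges join disjoint curves. Let $\cV$ and $\cW$ be the sets
of curves bounding disks in $V$ and in $W$. The distance of the
splitting is $d = \dC(\cV, \cW)$.

We always assume that $d \geq 3$. Then $M$ is hyperbolic, by
\cite{Hempel} and geometrization~\cite{Perelman}. A constant is
{\em universal} if it depends on nothing, not even on $g$. We write
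$x \preceq y$ when $x$ is at most a universal multiple of $y$.

\begin{define}
A {\em stack} is a finite sequence of disjoint surfaces
$S_1, \ldots, S_k$ in $M$, together with an ambient isotopy taking them
to successive levels of a product neighborhood of $S$.
\end{define}

Each $S_j$ is thereby identified with $S$. Curves which are homotopic
in the product region between $S_1$ and $S_k$ are identified with the
same curve of $S$. A subsequence of a stack is a stack, and so is the
image of a stack under an ambient isotopy.

\begin{remark}
\label{Rem:Carries}
The complement of a disk in $S_j$ carries all of $\pi_1(M)$, which is
not cyclic. So this complement is never contained in a ball or in a
solid torus.
\end{remark}

We say that a homomorphism to $\pi_1(M)$ {\em lifts} if it factors
through $\pi_1(V) \to \pi_1(M)$. This map is onto and $\pi_1(V)$ is
free, so a homomorphism lifts if and only if it factors through some
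free group. A homomorphism from a free product lifts if its
restrictions to the factors do. As $M$ is aspherical, a map from a
connected complex is homotopic into $V$ if and only if the induced
homomorphism lifts.

\subsection{Embedded and singular surfaces}
Suppose that $F \subset M$ is embedded and incompressible. Sweep $M$
out by copies of $S$. The intersections with $F$ trace out a path of
curves from $\cV$ to $\cW$. This path advances only at essential
saddles of $F$, and there are at most $|\chi(F)|$ of those. This is the
mechanism behind Hartshorn's bound.

If $F$ is singular then the loops of intersection are no longer simple
in $S$. They may fill $S$, and then they single out no curve at all. We
will instead build a stack of about $d$ surfaces, each of area about
$g$, whose short curves are far apart. We normalize all of them with
respect to a small complex containing $F$. The surfaces stay far apart
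in the curve complex, so no two become parallel along a curve. A count
in the manner of Kneser then shows that one of them misses $F$, except
within a disk.

\section{Graphs in surfaces}
\label{Sec:Graphs}

\subsection{Intersection numbers}
The following is a well-known refinement of Lemma~2.1 of~\cite{Hempel}.

\begin{lemma}
\label{Lem:Intersect}
For every $A \geq 1$ there is a constant $K_1(A) \geq 2$, independent
of $g$, such that $\iota(\alpha, \beta) \leq Ag$ implies
$\dC(\alpha, \beta) \leq K_1(A)$.
\end{lemma}

\begin{proof}
Put the curves in minimal position, with $m$ points of intersection. If
$m \leq 2g - 2$ then they do not fill, by an Euler characteristic
count, and their distance is at most two. Otherwise surger $\beta$
along a component of $\alpha \smallsetminus \beta$. The two resulting
curves are essential and each meets $\beta$ at most once. Together they
meet $\alpha$ at most $m$ times. So some curve within distance two of
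$\beta$ meets $\alpha$ at most $m/2$ times. Since $g \leq 2g - 2$ we
may take $K_1(A) = 2 + 2\lceil \log_2 A \rceil$.
\end{proof}

\subsection{The pinning lemma}
Let $G \subset S$ be a finite graph. We allow components which are
circles without vertices. A {\em cycle} of $G$ is an essential simple
closed curve contained in $G$. Call $G$ {\em essential} if it has a
cycle. An inessential graph is contained in a disk. We say that $G$
{\em fills} if every essential simple closed curve meets $G$. In that
case $H_1(G; \ZZ/2) \to H_1(S; \ZZ/2)$ is onto.

\begin{define}
There are two {\em moves} on graphs.
\begin{itemize}
\item A {\em deletion} removes the part of $G$ inside a disk whose
  boundary misses $G$.
\item A {\em cancellation} takes place in a small disk about an edge
  joining distinct vertices $x$ and $y$ of equal valence. It removes
  $x$, $y$ and the edge, and joins the other half-edges at $x$ to those
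  at $y$ by disjoint parallel arcs.
\end{itemize}
\end{define}

\begin{lemma}[Pinning lemma]
\label{Lem:Pin}
For every $A \geq 1$ there is a constant $K_2(A)$, independent of $g$,
with the following property. Suppose that $G$ has at most $Ag$
vertices, each of valence at most $A$, and that $G'$ is obtained from
$G$ by a sequence of moves. Then every cycle of $G'$ lies within
$K_2(A)$ of every cycle of $G$.
\end{lemma}

\begin{proof}
Each graph in the sequence obeys the same bounds as $G$ and lies in a
regular neighborhood of its predecessor. We may assume that $G'$ is
essential, and then so are all of the graphs. Set $K = K_1(2A)$.

\begin{claim}
\label{Clm:OneMove}
Two cycles lying in the same graph, or in consecutive graphs, are at
distance at most $K$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{Clm:OneMove}]
Two cycles of one graph can be perturbed so as to cross only near
vertices, and at most once near each. This also deals with a deletion.
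For a cancellation, collapse the cancelled edge to a point. The earlier
cycle passes through this point at most twice, and the later one at
most $A$ times. So the intersection number is at most
$Ag + 2A \leq 2Ag$. Apply Lemma~\ref{Lem:Intersect}.
\end{proof}

Let $r = \lfloor g/2A \rfloor$. Use every $(r+1)^{\rm st}$ cancellation
as a separator, to divide the sequence into blocks with at most $r$
cancellations each. There are at most $Ag/2$ cancellations in all and
$r + 1 > g/2A$. So there are at most $A^2 + 1$ blocks.

Consider a block leading from $H$ to $H'$. If $H$ does not fill then
some curve misses $H$ and, after an isotopy, misses $H'$. So cycles of
$H$ and of $H'$ are at distance at most two.

Suppose that $H$ fills. At most $2r$ vertices are cancelled during the
block. Remove them from $H$, along with the at most $2rA \leq g$ edges
that meet them. The image in $H_1(S; \ZZ/2)$ of the homology of what
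remains has dimension at least $2g - g > 0$. So what remains contains a
cycle. No cancellation in the block touches this cycle, and no deletion
can remove it. Thus $H$ and $H'$ have a cycle in common.

In both cases cycles of $H$ and of $H'$ are at distance at most $2K$.
Allowing $K$ for each separator, we may take $K_2(A) = 3K(A^2 + 1)$.
\end{proof}

\begin{remark}
M~Lackenby and J~Purcell~\cite{LP} follow a spine of a surface through
normalizing isotopies, obtaining bounds that depend on the genus. The
point of Lemma~\ref{Lem:Pin} is that about $g$ moves are needed to
travel any definite distance, while only about $g$ moves are available.
\end{remark}

\section{The counting lemma}
\label{Sec:Count}

\begin{define}
A {\em pattern} is a compact two-dimensional polyhedron $P \subset M$,
given as the union of a finite graph $P^1$ and finitely many
{\em faces}. A face is a compact connected orientable surface $F$ whose
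interior is embedded as a component of $P \smallsetminus P^1$. The
boundary of $F$, which may be empty, is divided into arcs called
{\em sides}, and each side is attached to an edge of $P^1$. The
{\em valence} of an edge is the number of sides attached to it; we
assume that this is positive. If $F$ has $s(F)$ sides then the
{\em size} of $P$ is
$$t(P) = \sum_F \bigl( 1 + |\chi(F)| + s(F) \bigr).$$
\end{define}

A surface transverse to $P$ meets $P$ in a graph, whose vertices are
the points of intersection with $P^1$.

\begin{lemma}[Counting lemma]
\label{Lem:Count}
For every $A \geq 1$ there is a constant $R(A)$, independent of $g$,
with the following property. Let $P$ be a pattern whose edges have
valence at most $A$. Let $S_1, \ldots, S_k$ be a stack and let
$\alpha_j \subset S_j$ be curves, all transverse to $P$. Suppose that
\begin{itemize}
\item $|S_j \cap P^1| \leq Ag$ and $|\alpha_j \cap P| \leq Ag$ for
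  every $j$,
\item the $\alpha_j$ are at distance at least $R(A)$ from each other
  and from $\cV \cup \cW$, and
\item $k > 6t(P) + 2$.
\end{itemize}
Then $S$ is isotopic to a surface meeting $P$ in an inessential graph.
\end{lemma}

\begin{proof}
Set $K = K_1(A) + K_2(A)$ and $R(A) = 2K + 1$. Let $G_j = S_j \cap P$.
By Lemmas~\ref{Lem:Intersect} and~\ref{Lem:Pin}, after any sequence of
moves every cycle of $G_j$ lies within $K$ of $\alpha_j$. Hence, after
any moves,
\begin{equation}
\label{Eqn:Apart}
\text{no cycle lies in $\cV \cup \cW$, and no two of the $G_j$ have
isotopic cycles.}
\end{equation}

We now normalize the stack. Suppose that it meets a face in a circle
bounding a disk $D$ in that face. Take $D$ innermost, with
$\bdy D \subset S_j$. By~\eqref{Eqn:Apart} the circle $\bdy D$ also
bounds a disk $E \subset S_j$. The sphere $D \cup E$ bounds a ball. By
Remark~\ref{Rem:Carries} the interior of this ball misses the stack.
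Isotope $E$ across the ball and slightly past $D$. This changes $G_j$
by a deletion.

Suppose that there are no such circles but that some arc of
intersection, together with a subarc of the interior of a side, bounds
a disk in a face. Take an outermost such disk and isotope the surface
across it. This changes one of the $G_j$ by a cancellation.

Each operation lowers the pair (number of vertices, number of circles)
in the lexicographic order. So we reach a stack to which neither
applies. Suppose, for a contradiction, that every $G_j$ is still
essential.

In a face $F$ the arcs and circles of intersection fall into maximal
parallel families. Here neighboring arcs in a family cobound a
rectangle whose other two edges lie in the interiors of sides. Double
$F$ and puncture the result at the endpoints of the sides. This gives a
surface of Euler characteristic $2\chi(F) - s(F)$, in which distinct
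families yield disjoint, non-isotopic, homotopically non-trivial
circles. So $F$ contains at most $3(1 + |\chi(F)| + s(F))$ families.
Call the first and last member of each family {\em extreme}. If a
family closes up around a torus face, call any one of its members
extreme. There are at most $6t(P)$ extreme members. Thus for some $j$,
with $1 < j < k$, the graph $G_j$ contains none.

Let $H$ be an essential component of $G_j$ and choose a side of $S_j$.
On that side every arc or circle of $H$ is adjacent to a rectangle or
annulus of its family. These pieces fit together along segments of
$P^1$. They form a product $H \times [0,1]$ whose interior misses the
stack and whose far end is a component $H'$ of $G_{j-1}$, $G_j$ or
$G_{j+1}$. The resulting map $H \to H'$ is a covering. It is injective
because the product reaches $H'$ from only one side. So it takes a
cycle of $H$ to a simple closed curve in $H'$, and the two are
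homotopic between $S_{j-1}$ and $S_{j+1}$. By~\eqref{Eqn:Apart} the
graph $H'$ is again an essential component of $G_j$.

Therefore, if an arc or circle lies in an essential component of $G_j$,
so do both of its neighbors. Moving along its family we find an extreme
member in $G_j$. This is the desired contradiction.
\end{proof}

\section{Heegaard surfaces of small area}
\label{Sec:SmallArea}

A curve on a surface of a stack is {\em short} if its length is less
than $200g$. The goal of this section is:

\begin{theorem}
\label{Thm:Stack}
There is a stack $S_1, \ldots, S_m$ such that
\begin{itemize}
\item every $S_j$ has area at most $200g$,
\item $S_1$ contains a short curve of $\cV$ and $S_m$ contains a short
  curve of $\cW$, and
\item for each $j < m$ some curve has short representatives on both
  $S_j$ and $S_{j+1}$.
\end{itemize}
\end{theorem}

The surfaces are leaves of a mean convex foliation, as constructed by
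T~Colding and D~Gabai in the appendix to~\cite{CG}. We go through the
construction since we need to know the isotopy classes of the leaves.

\subsection{Minimal surfaces and mean curvature flow}
A metric is {\em bumpy} if no closed immersed minimal surface has a
non-trivial Jacobi field. Such metrics are generic~\cite{White}. So we
may fix, for this section only, a bumpy metric on $M$ which is
$2$--bilipschitz to the hyperbolic metric and has sectional curvature at
most $-1/2$. By the Gauss equation there are no minimal spheres or
tori, and a minimal surface of genus at most $g$ has area less than
$8\pi g$. Stable minimal surfaces are strictly stable. By Sharp's
compactness theorem~\cite{Sharp} only finitely many closed embedded
minimal surfaces have area less than $8\pi g$ and index at most one.

We use two deep theorems. The first consists of the main theorem and
the local min-max theorem of~\cite{KLS}, which build on~\cite{Ketover}.
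A Heegaard surface of a compact manifold cuts it into two compression
bodies, possibly trivial. It is {\em strongly irreducible} if it has no
pair of disjoint essential disks on opposite sides.

\begin{theorem}[Ketover--Liokumovich--Song]
\label{Thm:KLS}
Give $M$ a bumpy metric.
\begin{enumerate}
\item A strongly irreducible Heegaard surface of $M$ is isotopic either
  to a minimal surface of index at most one, or to the boundary of a
  neighborhood of a non-orientable surface with a vertical handle
  attached.
\item Let $Q \subset M$ be a compact region with strictly stable
  minimal boundary, and let $H$ be a strongly irreducible Heegaard
  surface of $Q$. Then the interior of $Q$ contains a closed connected
  embedded minimal surface of index at most one. If this surface is
  two-sided then it is isotopic to a component of a surface obtained
  from $H$ by surgeries along disks in $Q$.
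\end{enumerate}
\end{theorem}

\begin{theorem}[Brendle--Huisken~\cite{BH}]
\label{Thm:BH}
Suppose that the boundary of a compact domain in $M$ has positive mean
curvature. Then there is a mean curvature flow with finitely many
surgeries starting at this domain. Either it vanishes in finite time or
its boundary converges smoothly to a union of stable minimal surfaces.
\end{theorem}

Along such a flow the domains strictly shrink and the area of the
boundary decreases. A surgery cuts the domain along a neck, which may
be taken as thin as we please. Only balls and solid tori are discarded.

Let $Q \subset M$ be a compression body with minimal boundary; it may
be a product or a handlebody. Suppose that a component $T$ of $\bdy Q$
is unstable. Push $T$ into $Q$ using the first eigenfunction of the
Jacobi operator. The new surface has smaller area and its mean
curvature vector points away from $T$. Apply Theorem~\ref{Thm:BH} to
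the side of this surface not containing $T$. The other components of
$\bdy Q$ are barriers, and the necks are too thin to meet them, so the
evolving surface remains in $Q$. As $Q$ is irreducible, a surgery along
an inessential circle only splits off a ball, which we ignore.

Thus we obtain disjoint surfaces, all parallel to $T$ and of smaller
area, and one of two things happens. Either we reach a surface on which
the waist of a neck is essential, or the surfaces converge smoothly to
a stable minimal surface in $Q$. In the first case $T$ is compressible
in $Q$. In the second case the limit is parallel to $T$, as compression
bodies contain no closed one-sided surfaces. We call this procedure
{\em flowing $T$ into $Q$}.

\subsection{Building the stack}

\begin{lemma}
\label{Lem:Inside}
Suppose that a stable minimal surface $T$ of genus $g$ bounds a
handlebody. Then the interior of the handlebody contains a minimal
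surface of index at most one which is parallel to $T$.
\end{lemma}

\begin{proof}
Consider the compression bodies $Q$ in the handlebody with
$\bdy_+ Q = T$ and with $\bdy_- Q$ stable minimal or empty. The
handlebody itself is one, and there are only finitely many. Choose $Q$
minimal under inclusion. A surface parallel to $T$ is a strongly
irreducible Heegaard surface of $Q$, since it has no essential disks on
one side. Let $T'$ be the minimal surface given by
Theorem~\ref{Thm:KLS}(2). It cuts off a smaller compression body
$Q' \subset Q$, with $\bdy_+ Q' = T$ and $T' \subset \bdy_- Q'$. By
minimality $T'$ is unstable.

Flow $T'$ into $Q'$. As $T'$ is incompressible in $Q'$, we converge to
a stable minimal surface parallel to $T'$. By minimality of $Q$ this
surface is not in the interior of $Q'$. So it is another component of
$\bdy Q'$, by the maximum principle. Hence $Q'$ is a product.
\end{proof}

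\begin{proof}[Proof of Theorem~\ref{Thm:Stack}]
The second alternative of Theorem~\ref{Thm:KLS}(1) does not occur. For
then one handlebody would be an interval bundle over a non-orientable
surface with $g$ cross-caps and one boundary component, and the
vertical boundary would compress in the other handlebody. Choose a
one-sided circle and an essential arc in the base which are disjoint.
The boundary of the M\"obius band over the circle misses a disk on each
side. This gives $d \leq 2$.

So $S$ is isotopic to a minimal surface of index at most one. Extend
this to a maximal stack of such surfaces. By Lemma~\ref{Lem:Inside} the
first and last of them are unstable. By Theorem~\ref{Thm:KLS}(2) each
product region between consecutive surfaces has an unstable boundary
component. Flow that component into the region. The flow converges to a
stable surface which, by maximality, is the other boundary component.

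Also flow the first and last surfaces into the two handlebodies at the
ends. By maximality these flows do not converge to stable surfaces. So
each reaches a surface with a very short essential waist. One waist
lies in $\cV$ and the other in $\cW$.

We now have a path of parallel surfaces joining these two, smooth
except at finitely many inessential surgeries. All have hyperbolic area
less than $32\pi g$. A closed Riemannian surface of positive genus and
area $a$ contains an essential simple closed curve of length at most
$\sqrt{2a}$; see~\cite{Hebda}. So each surface has a short curve, and
this curve remains short on nearby surfaces of a smooth family.

At a surgery, take the subsurface common to the surfaces before and
after, and cap off its tiny boundary circles with round hemispheres. A
shortest curve of the result can be pushed out of the hemispheres
without becoming longer. This gives a curve which is short both just
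before and just after the surgery. By compactness, finitely many
surfaces of the path form the required stack.
\end{proof}

\section{General position}
\label{Sec:General}

We return to the hyperbolic metric, and convert bounds on area into
bounds on intersection numbers.

\subsection{Triangulating the thick part}
Fix a Margulis constant $\mu < 1$, so that the set $\{\inj < \mu\}$ is a
disjoint union of metric neighborhoods of closed geodesics. In each of
these $\inj$ is an increasing function of the distance to the core.
Recall that $\inj$ is $1$--Lipschitz. Set $\epsilon = \mu/10$ and
$\delta = \epsilon/100$.

Choose a generic finite subset of $\{\inj \geq \epsilon\}$ which is
$\delta/3$--separated and $\delta$--dense. Let $X$ be the complex formed
by those of its Delaunay tetrahedra that meet
$\{\inj \geq 2\epsilon\}$. Then $X$ is an embedded geodesic simplicial
complex containing $\{\inj \geq 2\epsilon\}$. Its simplices have
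diameter at most $2\delta$, and each ball of radius $\delta$ meets a
universally bounded number of them.

Choose $\epsilon' \in (3\epsilon, 4\epsilon)$ so that
$\{\inj = \epsilon'\}$ is a union $\mathcal{T}$ of tori transverse to
$X$. A {\em tube} is a component of $\{\inj \leq \epsilon'\}$. The
tubes are solid tori, and their interiors contain the closure of
$M \smallsetminus X$. The lifts of the tubes to $\HH^3$ are convex and
are more than $\epsilon$ apart. So a triangle of $X$ meets at most one
tube, and meets it in a convex set.

Choose an interior point, called the {\em center}, of each triangle and
each tetrahedron. A {\em dual segment} of a triangle is the geodesic
from its center to the center of an adjacent tetrahedron. Let $\Xi$ be
the union of the dual segments, and put
$$P_0 = X^{(2)} \cup \mathcal{T}, \qquad
  P_0^1 = X^{(1)} \cup (X^{(2)} \cap \mathcal{T}).$$
These sets lie in $\{\inj \geq \epsilon\}$. By convexity, within any
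ball of radius $\delta$ the area of $P_0$ and the lengths of $P_0^1$
and $\Xi$ are universally bounded.

\subsection{Averaging}
The next lemma is a standard piece of integral geometry, in the spirit
of the deformation theorem of Federer and Fleming. Write $|\phi|$ for
the length or area of a piecewise smooth map $\phi$ from a finite
complex of dimension one or two.

\begin{lemma}
\label{Lem:Average}
There is a random diffeomorphism $\psi$ of $M$, isotopic to the
identity and moving points by at most $\delta$, with the following
property. Let $Z$ be one of $P_0$, $P_0^1$, $\Xi$, and let $\phi$ be a
piecewise smooth map from a finite complex to $M$. Then $\psi\phi$ is
almost surely transverse to all strata of $Z$. If the complex has
dimension $3 - \dim Z$ then the expected number of points of
$(\psi\phi)^{-1}(Z)$ is $\preceq |\phi|$.
\end{lemma}

\begin{proof}
Let $\{x_i\}$ be a maximal $\delta$--separated subset of
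$\{\inj \geq \epsilon\}$. Color the balls $B(x_i, 3\delta)$ with a
universal number $c$ of colors, so that balls of one color are
disjoint. In normal coordinates about $x_i$ define
$\psi_i(x) = x + b(x)v_i$. Here $b$ is a fixed bump function, supported
in $B(x_i, 3\delta)$ and equal to one near $B(x_i, 2\delta)$. The
vectors $v_i$ are independent and uniformly distributed in a small ball
about the origin of $\RR^3$. The radius of this ball is universal, and
is chosen so that each $\psi_i$ is a $2$--bilipschitz diffeomorphism
moving points by at most $\delta/c$. Let $\psi$ be the composition of
the $\psi_i$, one color at a time.

Fix $i$ and all of the vectors other than $v_i$. Write
$\psi = \psi'' \psi_i \psi'$, where $\psi'$ and $\psi''$ are
$2^c$--bilipschitz and do not depend on $v_i$. Suppose that
$\psi\phi(y) = z \in Z \cap B(x_i, \delta)$. Then
$\phi(y) \in B(x_i, 2\delta)$ and
$$v_i = (\psi'')^{-1}(z) - \psi'\phi(y).$$
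Regard the right side as a function of $(y, z)$. Sard's theorem gives
transversality for almost every $v_i$. In complementary dimensions, the
area formula bounds the expected number of solutions by a universal
multiple of the length or area of the part of $\phi$ lying over
$B(x_i, 2\delta)$. Now sum over $i$, noting that each point lies in at
most $c$ of these balls.
\end{proof}

\begin{lemma}
\label{Lem:Short}
There is a universal constant $K_0$ such that any two short curves on
one surface of a stack are at distance at most $K_0$.
\end{lemma}

\begin{proof}
Let $\alpha, \beta \subset S_j$ be short. By Lemma~\ref{Lem:Average} we
may move $S_j$ so that it is transverse to $X$ and so that
$\alpha \cup \beta$ meets $X^{(2)}$ in $\preceq g$ points. Every
component of $M \smallsetminus X^{(2)}$ lies in a tetrahedron or in a
tube. So, by Remark~\ref{Rem:Carries}, the graph $S_j \cap X^{(2)}$ has
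a cycle $\gamma$. Both $\iota(\alpha, \gamma)$ and
$\iota(\beta, \gamma)$ are $\preceq g$. Apply
Lemma~\ref{Lem:Intersect}.
\end{proof}

\section{High distance implies Area}
\label{Sec:Area}

\begin{theorem}
\label{Thm:Area}
There is a universal constant $C$ such that, if $n \geq 1$ and
$d \geq Cn$, then \Area\ holds.
\end{theorem}

Fix a piecewise smooth map $f \colon Y \to M$ of area at most $n$. We
may assume that $Y$ is connected. We must show that $f_*$ lifts.

\subsection{Discarding most of the tubes}
The edges of $Y$ may be very long, so $f$ may meet any number of tubes.
Each tube is surrounded by a {\em collar}, a component of
$\{6\epsilon \leq \inj \leq 7\epsilon\}$. The collar is foliated by tori
equidistant from the core and has width at least $\epsilon$. Call the
tube {\em heavy} if the area $a$ of $f$ over its collar is at least
$\epsilon\delta$, and {\em light} otherwise. The number of heavy tubes
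is $\preceq n$.

\begin{claim}
\label{Clm:Light}
It suffices to treat maps $f \colon Y \to M$, with $Y$ possibly
disconnected, which have area $\preceq n$ and stay at distance at least
$\epsilon$ from the light tubes.
\end{claim}

\begin{proof}
By the coarea formula the collar of a light tube contains an
equidistant torus, transverse to $f$, whose preimage is a graph of
$f$--length at most $a/\epsilon < \delta$. Cut $Y$ along these graphs.
Attach a cone to both copies of each of their components, and extend
$f$ by geodesic coning inside a ball of radius $\delta$. Call the
resulting complex $Y'$. The area of a hyperbolic cone is at most the
length of its base, so the area of $Y'$ is at most $n + 2n/\epsilon$.

The homomorphism $f_*$ factors through the free product of a free group
and the fundamental groups of the components of $Y'$. So it is enough
to treat these components. Those coming from the inside of one of the
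tori map into $\{\inj < \mu\}$. They have trivial or infinite cyclic
image in $\pi_1(M)$, and so they lift. The others stay at distance at
least $\epsilon$ from the light tubes.
\end{proof}

From now on $f$ is as in the claim. We keep the same division into
heavy and light tubes.

\subsection{Choosing the surfaces}
Consider any stack $S_1, \ldots, S_k$ of surfaces of area at most
$200g$, with short curves $\alpha_j \subset S_j$. By
Lemma~\ref{Lem:Average} the expected value of
\begin{equation}
\label{Eqn:Mean}
\frac{|(\psi f)^{-1}(\Xi)|}{n} + \frac{1}{kg} \sum_{j = 1}^k
\Bigl( |\psi(S_j) \cap P_0^1| + |\psi(\alpha_j) \cap P_0| \Bigr)
\end{equation}
is at most a universal constant $C_1$. Choose a universal constant
$A \geq \max\{4, 2C_1\}$ which also bounds the number of triangles at
each edge of $X$. Set $R = \max\{R(A), K_0 + 1\}$ and $L = R + K_0$.

Theorem~\ref{Thm:Stack} and Lemma~\ref{Lem:Short} give a sequence of
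short curves, leading from $\cV$ to $\cW$ in steps of size at most
$K_0$. Put $k = \lfloor d/L \rfloor - 1$. For $j = 1, \ldots, k$ choose
a curve $\alpha_j$ of the sequence with
$$jL \leq \dC(\cV, \alpha_j) \leq jL + K_0.$$
These curves are at distance at least $R$ from each other and from
$\cV \cup \cW$. As $R > K_0$ they lie on distinct surfaces. After
renumbering, these surfaces form a stack $S_1, \ldots, S_k$.

Choose $\psi$ so that \eqref{Eqn:Mean} is at most $C_1$ and all
intersections are transverse. Replace $f$, $S_j$ and $\alpha_j$ by
their images under $\psi$. Then $f$ misses the light tubes and all of
the centers, and meets $\Xi$ at most $C_1 n$ times. Also, for at least
half of the indices we have
$$|S_j \cap P_0^1| + |\alpha_j \cap P_0| \leq Ag.$$
Discard the other surfaces.

\subsection{Choosing the pattern}
{\em Mark} a triangle of $X$ if $f$ meets one of its dual segments. At
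most $C_1 n$ triangles are marked. Let $U$ be the union of $X^{(1)}$,
the marked triangles and the heavy tubes.

\begin{claim}
\label{Clm:Push}
The map $f$ is homotopic into $U$.
\end{claim}

\begin{proof}
Let $U_0$ be the closure of the part of $M \smallsetminus X$ lying in
the heavy tubes. The image of $f$ lies in $X \cup U_0$. Project radially
from the center of each tetrahedron. The image now lies in
$X^{(2)} \cup U_0$ and misses the centers of the unmarked triangles. If
a triangle is not contained in a heavy tube then its interior is open
in $X^{(2)} \cup U_0$. So we may project radially from the center of
every such triangle which is unmarked. The image then lies in $U$.
\end{proof}

Let $P \subset P_0$ be the union of the marked triangles and the
boundaries of the heavy tubes. Let $P^1 \subset P_0^1$ consist of the
edges of these triangles and of their intersections with these tori.
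The vertices are those of the triangles, the points where their edges
cross the tori, and one point on each circle of intersection. Then $P$
is a pattern whose edges have valence at most $A$.

Each triangle meets the tori in one circle or in at most three arcs. So
it contributes a bounded amount to the size of $P$. A torus containing
$e$ edges of $P^1$ contributes $\preceq e + 1$, by an Euler
characteristic count. Thus $t(P) \preceq n$. Note that the areas of the
tori play no role here.

\begin{proof}[Proof of Theorem~\ref{Thm:Area}]
If $C$ is large enough then $k/2 > 6t(P) + 2$. By
Lemma~\ref{Lem:Count} there is a Heegaard surface $S'$ for which
$S' \cap P$ is inessential. We may assume that $S'$ is transverse to
$X^{(1)}$. So there is an open disk $D \subset S'$ containing
$S' \cap (P \cup X^{(1)})$.

The surface $S' \smallsetminus D$ is connected and misses the
boundaries of the heavy tubes. By Remark~\ref{Rem:Carries} it is not
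inside a tube. So it misses $U$. By Claim~\ref{Clm:Push} the map $f$ is
homotopic into the complement of $S' \smallsetminus D$. This complement
consists of two open handlebodies joined along the disk $D$, so its
fundamental group is free. Hence $f_*$ lifts, on every component of
$Y$.
\end{proof}

\section{Area implies Hom}
\label{Sec:Hom}

Here and in the next section, each implication replaces $n$ by a
universal multiple. This is absorbed into the constant $C$. The
construction below is due to D~Cooper~\cite{Cooper}; the idea that
cyclic subgroups should cost nothing comes from T~Delzant and
L~Potyagailo~\cite{DP}.

\begin{lemma}
\label{Lem:Straight}
Suppose that $\Gamma$ has a presentation of length at most $n$. Then
every homomorphism $\rho \colon \Gamma \to \pi_1(M)$ is induced by a
piecewise smooth map, of area at most $3\pi n$, from a finite
two-complex with fundamental group $\Gamma$.
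\end{lemma}

\begin{proof}
For each generator $x$ take a circle, joined to a base point by an arc.
If $\rho(x)$ is trivial, map both to the base point of $M$. Otherwise
map the circle to the closed geodesic in the free homotopy class of
$\rho(x)$. Map the arc to a geodesic segment so that the resulting
based loop represents $\rho(x)$.

A syllable $x^e$ is represented by the path which runs along the arc,
winds $e$ times around the circle, and returns. Its image consists of
at most three geodesic segments. So a relator with $s$ syllables lifts
to a closed polygon in $\HH^3$ with at most $3s$ sides. Cone this
polygon from a vertex. We obtain a two-cell made of at most $3s$
geodesic triangles, each of area less than $\pi$.
\end{proof}

Conclusion \Hom\ follows from Lemma~\ref{Lem:Straight} and
Theorem~\ref{Thm:Area}.

\begin{remark}
\label{Rem:Sharp}
The linear rate is optimal in every genus. Let $h$ be a pseudo-Anosov
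map of $S$ whose stable and unstable laminations are not limits of
curves of $\cV$. Let $M_m$ be the manifold whose two handlebodies have
disk sets $\cV$ and $h^m(\cV)$. By Theorem~1.1 of~\cite{AS} the
distance of this splitting grows linearly in $m$. On the other hand
$\pi_1(M_m)$ has a presentation of length linear in $m$. To see this,
take $m + 1$ copies of a presentation of $\pi_1(S)$, use $h$ to express
the generators of each copy in terms of those of the one before, and
kill a system of meridians at both ends. Finally, the identity map of
$\pi_1(M_m)$ does not lift, as this group is not free when $m$ is
large.
\end{remark}

\section{Hom implies Loop, Vol and Univ}
\label{Sec:Rest}

\begin{lemma}
\Hom\ implies \Loop.
\end{lemma}

\begin{proof}
As $M$ is aspherical we may assume that the surface $F$ has positive
genus. Its fundamental group has a presentation of length at most $4n$.
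So the given map factors, up to homotopy, through a graph. Make $F$
transverse to the midpoints of the edges. Their preimages cut $F$ into
pieces, each of which maps trivially to $\pi_1(M)$. Add further
disjoint circles inside the pieces until all pieces are planar. Every
one of the circles is null-homotopic in $M$. Attach two-handles along
them and cap off the resulting spheres. This gives a handlebody bounded
by $F$, and the map extends over it since $\pi_2(M) = 0$.
\end{proof}

\begin{lemma}
\Hom\ implies \Vol.
\end{lemma}

\begin{proof}
By a theorem of J{\o}rgensen and Thurston (see~\cite{KR}) the manifold
$N$ is obtained, by Dehn filling some boundary tori, from a compact
manifold triangulated with $\preceq n$ tetrahedra. Choose a maximal tree
in the one-skeleton which restricts to a maximal tree in each boundary
torus. Take the remaining edges as generators and the triangles as
relators. For each filling add a generator $z$ representing the core.
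For each generator lying in the filled torus add a relator, of two
syllables, equating it to the appropriate power of $z$. This presents
$\pi_1(N)$ with length $\preceq n$.
\end{proof}

\begin{lemma}
\label{Lem:Univ}
\Hom\ implies \Univ.
\end{lemma}

\begin{proof}
The group $\pi_1(M)$ contains a free group of rank two. So a universal
sentence true in $\pi_1(M)$ is true in that free group.

Conversely, suppose that the sentence fails in $\pi_1(M)$ at a tuple
$a$. Let $\Gamma$ be generated by the variables, with relations those
equations of the sentence that $a$ satisfies. By \Hom\ there is a lift
$\tilde{a}$ of $a$ to $\pi_1(V)$ which satisfies these equations. Any
equation satisfied by $\tilde{a}$ is also satisfied by $a$. So the
sentence fails at $\tilde{a}$. Finally, $\pi_1(V)$ embeds in the free
group of rank two.
\end{proof}

This finishes the proof of Theorem~\ref{Thm:Main}.

\begin{proof}[Proof of Corollary~\ref{Cor:Limit}]
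Suppose that tuples $a_i$ in $\pi_1(M_i)$, all of one size, converge in
the space of marked groups. Fix $r$. As in the proof of
Lemma~\ref{Lem:Univ}, for large $i$ the tuple $a_i$ has a lift to a
free group satisfying exactly the same relations with at most $r$
letters. So the limit is also a limit of marked free groups. That is,
it is a limit group~\cite{ChG}.

For the second statement, Maher~\cite{Maher} shows that the distance of
the random splitting tends to infinity in probability. Now apply \Univ.
\end{proof}

\end{document}
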